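\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\W}{\mathrm W}
\newcommand{\RSW}{\mathrm{RSW}}

\begin{document}
\title{The Harris criterion for random bond FK-percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider FK-percolation on the square lattice with $1<q<4$ and i.i.d.\ edge parameters of self-dual law. For $q<2$, we prove that weak disorder of fixed strength is irrelevant: in almost every environment, the loops converge to the same conformal loop ensemble as in the homogeneous model. For $q\ne2$ and bounded disorder, we determine the order of magnitude of the disorder at which the box-crossing property is lost in a system of size $N$. When $q>2$ it is $N^{-(1-\iota)+o(1)}$, where $\iota$ is the mixing rate exponent, as predicted by the Harris criterion. The window previously known for independent bonds was $N^{-(2-\iota)/3+o(1)}$.
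\end{abstract}

\section{Introduction}

\subsection{General context}

Harris \cite{Har} predicted that weak independent disorder leaves a planar continuous phase transition unchanged if the correlation length exponent satisfies $\nu>1$, and changes it if $\nu<1$. For FK-percolation, the scaling relations of Duminil-Copin and Manolescu \cite{DM} give $\nu=1/(2-\iota)$, where $\iota$ is the mixing rate exponent. The threshold $\iota=1$ corresponds to $q=2$. Classical results on the disordered model include the rounding of first order transitions \cite{AW}, a lower bound on the finite-size correlation length exponent \cite{CCFS}, and the divergence of the susceptibility at the self-dual point \cite{CS}.

The closest work to ours is by Av\'erous and Mahfouf \cite{AM}. Let $\W(N)$ be the critical window of the homogeneous model at size $N$. They prove that independent bonds, centred by a condition on two moments, preserve the box-crossing property as long as their standard deviation is below $\W(N)^{1/3}$, up to logarithms and an inequality on $\iota$ which is now known for $q<4$. They ask whether a stronger condition on independent bonds gives a polynomially larger window. They reach the window suggested by Harris, up to logarithms, only after adding to each bond a correction that depends on the whole environment. For $q=2$, weakly random environments are also studied in \cite{Mah}, and convergence to $\mathrm{SLE}_{16/3}$ for weak symmetric two-valued disorder of fixed strength is proved in \cite{OAI2}. We know of no such result for any other $q>1$.

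We answer the question of \cite{AM} for i.i.d.\ environments whose law is exactly self-dual. The proofs use two recent preprints on the homogeneous model: the convergence of the critical loops to CLE \cite{OAI1}, and the value of $\iota$, which Pei \cite{Pei} deduced from it and from \cite{LWZ}. Both are stated in Section \ref{sec:pure}.

\subsection{Setting and notation}

Fix $1<q<4$ and set
\[
\kappa=\frac{4\pi}{\arccos(-\sqrt q/2)}\in(4,6),\qquad \iota=\frac{3\kappa}8-1\in\Big(\frac12,\frac54\Big).
\]
Thus $\iota-1$ has the sign of $2-q$. Write $\phi^\xi_G$ for the FK measure on $G$ at $p_c=\sqrt q/(1+\sqrt q)$ with boundary condition $\xi$, and $\phi$ for the critical measure in the plane. The free and wired conditions are denoted $0$ and $1$. We encode edge parameters $\mathbf p_e\in(0,1)$ by $x_e\in(-1,1)$, where
\[
\frac{\mathbf p_e}{1-\mathbf p_e}=\sqrt q\,\frac{1+x_e}{1-x_e}.
\]
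Then $|x_e|\asymp|\mathbf p_e-p_c|$, and duality changes the sign of $x_e$. With $s_e=2\omega_e-1$, the FK measure in the environment $x$ is
\[
\phi^\xi_{G,x}[\omega]\ \propto\ \phi_G^\xi[\omega]\prod_e(1+x_es_e).
\]
A random environment is \emph{self-dual} if the $x_e$ are i.i.d.\ and symmetric. The symbols $\bP$, $\bE$ and $\|\cdot\|_p$ refer to the environment.

We use the loop representation. Each edge is a diagonal of a square \emph{tile}, and at $x=0$ the weight of a configuration is $\sqrt q$ per loop. A \emph{strand} is a piece of a loop. A \emph{box} is a square made of tiles. The origin is the centre of a tile, and $\Lambda_r$ is the box of radius $r$ around it. The strands in a box link the points of its boundary in pairs, forming its \emph{internal pattern}. A boundary condition on a box is a planar \emph{external pattern}. We write $\rho$ for the quarter turn of the loop configuration about the centre of a tile. It preserves $\phi$ and exchanges primal and dual.

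The mixing rates and the homogeneous window are
\[
\Delta(R)=\phi^1_{\Lambda_R}[\omega_{e_0}]-\phi^0_{\Lambda_R}[\omega_{e_0}],\qquad \Delta(r,R)=\frac{\Delta(R)}{\Delta(r)},\qquad \W(R)=\frac1{R^2\Delta(R)},
\]
where $e_0$ is the central edge. Unless stated otherwise, $c$, $C$ and the constants in $\lesssim,\asymp$ depend only on $q$ and on the exponents that have been fixed.

\begin{definition}[{\cite[Definition 1.4]{AM}}]
An environment on the torus $(\mathbb Z/N\mathbb Z)^2$ satisfies $\RSW(\delta,N)$ if the following holds for every $2$ by $1$ rectangle $\cR$ of size at most $N/4$. Let $\cR'$ be the concentric rectangle of twice the size. Both primal crossings of $\cR$ have $\phi^0_{\cR',x}$-probability at least $\delta$, and both dual crossings have $\phi^1_{\cR',x}$-probability at least $\delta$.
\end{definition}

\subsection{Main results}

For $q<2$, the disorder need not tend to zero with the size of the system.

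\begin{theorem}\label{thm:irrelevant}
Let $1<q<2$. There is $\sigma_0>0$ such that the following holds for every self-dual environment in the plane with $\|x_e\|_2\le\sigma_0$. Almost surely, the infinite-volume measure $\phi_x$ is unique, and its loops, rescaled by $1/N$, converge in law to the nested whole-plane $\mathrm{CLE}_\kappa$ as $N\to\infty$.
\end{theorem}

The property $\RSW(\delta,N)$ concerns all rectangles at once. We determine its window. Set
\[
\W_*(N)=\begin{cases}\W(\sqrt{\log N})=(\log N)^{-(2-\iota)/2+o(1)}&\text{if }1<q<2,\\[2pt]
(N\Delta(N))^{-1}=N^{-(1-\iota)+o(1)}&\text{if }2<q<4.\end{cases}
\]

\begin{theorem}\label{thm:window}
Let $q\in(1,4)\setminus\{2\}$. Let $x_e=\sigma_N\chi_e$, where $\sigma_N\in(0,1)$ and the $\chi_e\in[-1,1]$ are i.i.d.\ with a fixed symmetric law other than $\delta_0$.
\begin{enumerate}
\item There is $\delta=\delta(q)>0$ such that $\bP[\RSW(\delta,N)]\to1$ if $\sigma_N/\W_*(N)\to0$.
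\item For every $\delta>0$, one has $\bP[\RSW(\delta,N)]\to0$ if $\sigma_N/\W_*(N)\to\infty$.
\end{enumerate}
\end{theorem}

For $q=3$, this replaces the window $N^{-2/5+o(1)}$ of \cite{AM} by the optimal $N^{-1/5+o(1)}$. For $q<2$, the window is set by rare regions of size $\sqrt{\log N}$. The next statement is quantitative and requires only a moment.

\begin{theorem}\label{thm:moments}
Let $1<q<4$ and $\eta>0$. Set $M(N)=N\Delta(N)$ if $q>2$, and $M(N)=N^\eta$ if $q\le2$. There are $\delta=\delta(q)>0$ and $C,p_0$ depending on $q,\eta$ such that, for every self-dual environment, every $N$ and every $p\ge p_0$,
\[
\bP[\RSW(\delta,N)]\ge1-\big(C\sqrt p\,\|x_e\|_p\,M(N)\big)^p.
\]
\end{theorem}

Our environments form a smaller class than those of \cite{AM}. Some restriction is needed, since the centring used there allows a drift of the order of the cube of the standard deviation \cite[Section 4.3]{AM}. We do not determine the window at $q=2$ beyond $N^{-o(1)}$. We also leave out $q=4$, where the exponents $(2-\iota)/3$ and $1-\iota$ coincide.

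As in \cite{AM}, we interpolate between the random and homogeneous environments, and separate fluctuations from drift. The drift is what limits the window there. For a self-dual law, the drift created by an edge is invariant under $\rho$. Section \ref{sec:gap} shows that $\rho$-invariant observables forget boundary conditions much faster than $\Delta$. Section \ref{sec:erase} transfers this to the random environment by induction on scales, and Section \ref{sec:main} proves the theorems.

\section{Background on the homogeneous model}\label{sec:pure}

\subsection{Estimates on the lattice}

We use the FKG inequality, the domain Markov property and the following results.
\begin{itemize}
\item[(F1)] \cite{DST}, \cite[Theorem 1.2]{DMT}. At $p_c$, a quad of bounded extremal length is crossed with probability bounded below, whatever its boundary condition. The same holds for the dual.
\item[(F2)] \cite[Theorem 1.6]{DM}. If $2r\le R$ and $E$ is an event in $\Lambda_r$, then $|\phi^\xi_{\Lambda_R}[E]-\phi[E]|\lesssim\Delta(r,R)\phi[E]$. The probability of four alternating arms satisfies $\pi_4(r,R)\lesssim(r/R)^c\Delta(r,R)$.
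\item[(F3)] \cite[Section 6]{DMT}. Three alternating arms in a half-plane, and five arms of types $11010$ in the plane, have probability $\lesssim(r/R)^2$ between scales $r$ and $R$. By (F1), a further arm costs a positive power. Hence there is $c_6>0$ such that six arms of types $101010$ or $110110$ have probability $\lesssim(r/R)^{2+c_6}$.
\item[(F4)] \cite[Theorem 1.3 and its proof]{DM}, with the scaling relation for the characteristic length from the same paper. In a constant environment $x\equiv a\ge K\W(R)$, the probability of a dual crossing of $\Lambda_{2R}\setminus\Lambda_R$ tends to $0$ as $K\to\infty$, uniformly in $R$ and in the boundary condition.
\item[(F5)] \cite[Theorem 1.1]{Pei}. One has $\Delta(r,R)=(r/R)^{\iota+o(1)}$ as $R/r\to\infty$, uniformly in $r$.
\end{itemize}

For domains $K\subset K'$, let $O^+$ and $O^-$ be the events that $K'\setminus K$ contains a primal, respectively dual, circuit around $K$.

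\begin{lemma}\label{lem:order}
Let $P$ be an FK measure in any environment, and let $P'=P[\,\cdot\,|E]$, where $E$ is an increasing event depending on edges outside $K'$. For every configuration $\zeta$ in $K$,
\[
\frac{P'[O^-]}{P[O^-]}\le\frac{P'[\zeta]}{P[\zeta]}\le\frac{P'[O^+]}{P[O^+]}.
\]
The same holds if $P'$ is obtained by raising the boundary condition. The inequalities are reversed if $E$ is decreasing.
\end{lemma}
\begin{proof}
Given the innermost open circuit, its exterior has the same law as if its whole interior were open. By FKG, $P[E|\zeta]\le P[E|K\text{ open}]\le P[E|O^+]$. Similarly $P[E|\zeta]\ge P[E|O^-]$. Now apply Bayes' formula. To raise a boundary condition, add edges of vanishing weight and condition them to be open.
\end{proof}

In particular, suppose that $O^+$ and $O^-$ have probability at least $0.9$ under all boundary conditions. Then for events $E$ inside $K$ and $E'$ outside $K'$,
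\begin{equation}\label{eq:ratio}
0.8\,P[E]P[E']\le P[E\cap E']\le1.25\,P[E]P[E'].
\end{equation}
This also holds when $P$ is a mixture over boundary conditions.

\begin{lemma}\label{lem:TV}
At $p_c$, the laws of the external pattern of $\Lambda_r$ under any two boundary conditions on $\Lambda_R$ are at total variation distance $\lesssim\Delta(r,R)$.
\end{lemma}
\begin{proof}
Let $s$ be the first of $2r,4r,\dots$ for which at most two strands cross $\Lambda_s\setminus\Lambda_r$. This annulus determines both $s$ and the external pattern of $\Lambda_r$. By (F2), the distance is $\lesssim\sum_{s\le R/2}\pi_4(r,s/2)\Delta(s,R)+\pi_4(r,R/4)\lesssim\Delta(r,R)$.
\end{proof}

\subsection{Polygons and the scaling limit}

A \emph{polygon} $D$ is a bounded simply connected domain containing $0$, with $2n\ge0$ distinct marked prime ends and an external pattern linking them. Its boundary arcs are coloured alternately wired and free, with a single colour if $n=0$. Let $\psi_D:\DD\to D$ be the conformal map with $\psi_D(0)=0$ and $\psi_D'(0)>0$. We call $D$ \emph{tame} if $\psi_D$ extends continuously to $\overline\DD$, is injective on the union of the closed wired arcs, and is injective on the union of the closed free arcs. We write $D_k\to D$ if the maps converge uniformly, the marked angles converge, and the colours and patterns agree. The map $\rho$ rotates a polygon and exchanges its colours. The disc of radius $r$ around $0$ is denoted $B_r$.

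Let $A=V\setminus\overline H$, where $0\in H\Subset V$ are Jordan domains. Reveal everything outside $V$, and follow each strand entering $V$ until it leaves $V$ or reaches $H$. The unexplored component of $0$ is a polygon $\cD_A$, called the \emph{flower} after \cite{DM}. Its marked points are the tips of the strands that cross $A$. We call $A$ \emph{rectilinear} if it is bounded by finitely many segments parallel to the edges of the lattice.

\begin{itemize}
\item[(F6)] \cite[Theorem 1.1(ii)]{OAI1}. As the mesh tends to $0$, the loops of $\phi$ converge in law to the nested whole-plane $\mathrm{CLE}_\kappa$, whose law we denote $\PP$. Here two collections are $\eps$-close if a partial bijection matches all loops of spherical diameter above $\eps$, and matched loops are within spherical distance $\eps$ up to parametrisation.
\item[(F7)] \cite[Theorems 1.6, 1.7, Proposition 1.10, Section 1.2.2]{AMY}. Each polygon carries a law $\PP_D$ of chords and nested loops, the multichordal $\mathrm{CLE}_\kappa$. This family is conformally invariant and weakly continuous in the marked points. Given the exploration defining $\cD_A$, the remainder has law $\PP_{\cD_A}$. The analogous Markov property holds along a chord and along a CLE exploration path.
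\end{itemize}

The Markov property for $\cD_A$ also holds under $\PP$, by applying it inside a large loop \cite{MWW}. Loops are always taken with their primal and dual sides marked. Under $\PP$, the two consistent markings are equally likely by self-duality; see \cite[Section 3]{Pei}. The following proposition is proved in Appendix \ref{app}. In it, $h$ is the mesh.

\begin{proposition}\label{prop:poly}
Let $D$ be a polygon and $A\Subset D$ a rectilinear annulus. All laws below are those of $\cD_A$.
\begin{itemize}
\item[(i)] The law under $\phi$ converges to the law under $\PP$ as $h\to0$. The law under $\PP_D$ is a weak limit of laws under measures $\phi[\,\cdot\,|\cU]$, where $\cU$ depends on the edges outside any prescribed compact subset of $D$. Both limits are carried by tame polygons. Once the external pattern is forgotten, the second is at most $C$ times the first, where $C$ depends only on $A$ and $\mathrm{dist}(A,\partial D)$.
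\item[(ii)] If $D$ is tame and lattice polygons $D^h$ converge to $D$, then the law under $\phi_{D^h}$ converges weakly to the law under $\PP_D$. For two such approximations, the total variation distance between the lattice laws tends to $0$.
\item[(iii)] If $D_k\to D$ are tame, the laws under $\PP_{D_k}$ converge in total variation.
\item[(iv)] Let $D$ be a disc with $n\in\{1,2\}$. Changing the colour of an arc of angle $\eps$ changes the law by $o(1)$ in total variation as $\eps\to0$. This is uniform in the marked points and locally uniform in the radius.
\end{itemize}
\end{proposition}

\section{Self-dual observables of the homogeneous model}\label{sec:gap}

\subsection{Statement of the result and setup of the proof}

Fix an exponent
\begin{equation}\label{eq:gamma}
0<\gamma<\min\{1+\iota,\ \kappa-2,\ 1+6/\kappa,\ 2+c_6\}.
\end{equation}
The last three numbers exceed $2$. We take $\gamma>2$ if $q<2$, and $\gamma>2\iota$ if $q>2$. For $q=2$, we may take $\gamma$ as close to $2$ as we like.

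\begin{proposition}\label{prop:gap}
Let $R\ge4r$. Let $f$ be a function of the edges of $\Lambda_r$ with $\phi[f]=0$, and let $g$ be a function of the internal pattern of $\Lambda_R$ with $|g|\le1$. For every boundary condition $\xi$,
\[
|\phi^\xi_{\Lambda_R}[fg]|\lesssim\Delta(r,R)\,\phi[|f|].
\]
If $f$ is $\rho$-invariant, then $\Delta(r,R)$ may be replaced by $(r/R)^\gamma$.
\end{proposition}

We reduce this to a Liouville theorem by compactness, in the manner of \cite{AL}. A \emph{field} is a real measurable function $F$ on polygons such that $|F|_r:=\sup_{D\supset\overline B_r}|F(D)|$ is finite for all $r>0$, and
\begin{equation}\label{eq:field}
F(D)=\EE_D[F(\cD_A)]\qquad\text{for all }D\text{ and all annuli }A\Subset D.
\end{equation}
By (F7), a function satisfying \eqref{eq:field} on the polygons contained in some disc $B_r$ extends uniquely to a field, by the same formula. So does a function satisfying it for tame polygons and rectilinear annuli. In particular, if $\varphi$ is a conformal germ fixing $0$, then $D\mapsto F(\varphi(D))$ extends to a field $F\circ\varphi$.

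\begin{lemma}\label{lem:field}
Let $F$ be a field and $\eta>0$.
\begin{itemize}
\item[(a)] If $D,D'\supset\overline B_R$ and $r\le R$, then $|F(D)-F(D')|\le C_\eta(r/R)^{\iota-\eta}|F|_r$.
\item[(b)] There is $\eps=\eps(\eta)>0$ such that $|F\circ\varphi-F|_r\le\eta|F|_{r/100}$ whenever $\varphi$ is conformal on $B_r$, fixes $0$, and satisfies $|\varphi(z)-z|\le\eps r$ there.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{eq:field}, Lemma \ref{lem:TV}, (F5) and Proposition \ref{prop:poly}(i), since total variation is weakly lower semicontinuous.

For (b), take $r=1$ by scaling. Choose rectilinear annuli $A\Subset B_{1/4}\setminus \overline B_{1/10}$ and $A'\Subset B_{1/20}\setminus\overline B_{1/100}$ around $0$. Let $d_\varphi(D)$ be the total variation distance between the laws of $\cD_{A'}$ under $\PP_{\varphi(D)}$ and $\PP_D$, maximised over the external pattern of $D$. For $D\supset\overline B_1$, Proposition \ref{prop:poly}(i) gives
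\[
|(F\circ\varphi-F)(D)|\le2|F|_{1/100}\,\EE_D[d_\varphi(\cD_A)]\lesssim|F|_{1/100}\,\EE[d_\varphi(\cD_A)].
\]
The last expectation tends to $0$ with $\eps$, by Proposition \ref{prop:poly}(iii) and dominated convergence.
\end{proof}

\subsection{A Liouville theorem}

\begin{proposition}\label{prop:liouville}
A $\rho$-invariant field with $|F|_r=O(r^{-\gamma})$ as $r\to0$ is constant.
\end{proposition}

\begin{proof}
We show that $F$ depends on finitely many parameters for each $n$, and then treat increasing values of $n$.

\paragraph{Step 1: Removing the dependence on the shape.}
Let $\varphi(z)=z+O(z^2)$. When $mr$ is small, the iterate $\varphi^m$ is conformal on $B_r$ and moves points by $O(mr^2)$. The fields $G_m=F\circ\varphi^m-F$ satisfy the identity behind Marchaud's inequality,
\[
2G_m=G_{2m}-(G_m\circ\varphi^m-G_m).
\]
Let $b(s)=\sup\{r^\gamma|G_m|_r:m\ge1,\ mr\le s\}$. This is finite for small $s$ by Lemma \ref{lem:field}(b). Applying that lemma to $G_m$, we get for any $\eta>0$ and all small $s$
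\[
2b(s)\le b(2s)+100^\gamma\eta\, b(s).
\]
Iteration gives $b(s)=O(s^{1-\eta'})$ for every $\eta'>0$. Thus $|G_1|_r=O(r^{1-\eta'-\gamma})$. Since $\gamma<1+\iota$, letting $r\to0$ in Lemma \ref{lem:field}(a) shows that $F\circ\varphi-F$ is a constant $c(\varphi)$. This constant is additive under composition.

If $\varphi(z)=z+O(z^4)$, then Lemma \ref{lem:field}(b) applies to $\varphi^m$ with $r$ of order $m^{-1/3}$. Hence $m|c(\varphi)|=O(m^{\gamma/3})$, and $c(\varphi)=0$ because $\gamma<3$. For a general germ $\varphi(z)=z+a_2z^2+a_3z^3+\cdots$, set $\varphi_j(z)=\mathrm i^{-j}\varphi(\mathrm i^jz)$. Invariance under $\rho$ gives $c(\varphi_j)=c(\varphi)$. Both $a_2$ and $a_3-a_2^2$ are additive under composition, so $\varphi_0\circ\varphi_1\circ\varphi_2\circ\varphi_3(z)=z+O(z^4)$. Therefore $c(\varphi)=0$.

Apply this to $\varphi(z)=\psi_D(e^{-t}z)$, where $t=\log\psi_D'(0)$. For given colours and pattern, it shows that $F(D)=\cF(t,\theta_1,\dots,\theta_{2n})$, where the $\theta_i$ are the marked angles. The function $\cF$ is continuous by Proposition \ref{prop:poly}(iii), and $\sup|\cF(t,\cdot)|=O(e^{-\gamma t})$ as $t\to-\infty$.

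\paragraph{Step 2: The rotational average for $n\le1$.}
Let $\overline F$ be the average of $F$ over rotations, which is again a field. For $n\le1$ it is a function $\overline\cF(t,\theta)$, where $\theta\in[0,2\pi]$ is the angle of the wired arc. By $\rho$-invariance it is symmetric under $\theta\mapsto2\pi-\theta$.

Explore towards $0$, first along the chord and then along CLE exploration paths. Use the decrease of $t$ as time. The unexplored polygon always has $n\le1$, and its wired angle solves
\[
d\theta_s=\sqrt\kappa\,dB_s+\tfrac{\kappa-4}2\cot(\theta_s/2)\,ds,
\]
with instantaneous reflection at $0$ and $2\pi$ \cite{She,SSW}. At time $s$ this polygon contains $B_{e^{t-s}/4}$. Thus \eqref{eq:field} with a small annulus and (F7) give $\overline\cF(t,\theta)=\EE_\theta[\overline\cF(t-s,\theta_s)]$.

The process $y=\cos(\theta/2)$ is the Jacobi diffusion with generator $\frac\kappa8(1-y^2)\partial_y^2-\iota y\partial_y$. Its orthogonal polynomials form an eigenbasis, and the one of degree $k$ decays at rate $\frac\kappa8k(k-1)+k\iota$. Only even degrees occur in $\overline\cF$, and the rate for $k=2$ is $\kappa-2>\gamma$. Letting $s\to\infty$ shows that $\overline\cF$ is constant. Subtract this constant from $F$. Now $F=0$ for $n=0$, and $F$ has zero rotational average for $n=1$.

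\paragraph{Step 3: Two and four marked points.}
Let $m=2n\in\{2,4\}$, and suppose that $F$ vanishes on polygons with fewer marked points. Fix the colours and the pattern, and order the angles as $\theta_1<\dots<\theta_m<\theta_1+2\pi$. By Proposition \ref{prop:poly}(iv), $\cF$ tends to $0$ when two angles merge.

Write $\theta_{ij}=(\theta_i-\theta_j)/2$. When the chord from the $i$-th point is grown, the angles have generator
\[
\mathcal A_i=\tfrac\kappa2\partial_i^2+\kappa(\partial_i\log\cZ)\partial_i+\sum_{j\ne i}\cot\theta_{ji}\,\partial_j.
\]
For $m=2$, $\cZ=|\sin\theta_{12}|^{1-6/\kappa}$. For $m=4$, $\cZ$ is a positive combination of the two pure partition functions \cite{MW}. Each of these is the product of $|\sin\theta_{ij}|^{1-6/\kappa}$ over its two links and of a bounded positive function of the cross-ratio. Set $\Pi=\prod_{i<j}|\sin\theta_{ij}|^{2/\kappa}$. Since $\kappa>4$, the product $\cZ\Pi$ is bounded. Both $\cZ$ and $\Pi$ are eigenfunctions of the radial BPZ operators
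\[
\tfrac\kappa2\partial_i^2+\sum_{j\ne i}\Big(\cot\theta_{ji}\,\partial_j-\frac{6-\kappa}{4\kappa\sin^2\theta_{ji}}\Big),
\]
with respective eigenvalues $\frac{(6-\kappa)(\kappa-2)}{8\kappa}$ and $\frac{1-m^2}{2\kappa}$; see \cite{FLW,HL}. Consequently, multiplication by $\cZ/\Pi$ conjugates $\mathcal A=\frac1m\sum_i\mathcal A_i$ to $\mathcal L-\alpha_m$, where
\[
\mathcal L=\frac1m\sum_i\Big(\frac\kappa2\partial_i^2+2\sum_{j\ne i}\cot\theta_{ij}\,\partial_i\Big),\qquad\alpha_m=\frac{4m^2-(\kappa-4)^2}{8\kappa}.
\]
This is the link with circular Dyson Brownian motion found in \cite{Car}. The diffusion generated by $\mathcal L$ has no collisions and is reversible for the density $\Pi^4$.

As in Step 2, $\cF$ is a local martingale along each chord. Thus $\partial_t\cF=\mathcal A_i\cF$ in distributions for each $i$. Averaging gives the parabolic equation $\partial_t\cF=\mathcal A\cF$, so $\cF$ is smooth. Since $\cF$ is bounded on compact time intervals and vanishes at collisions, it evolves by the semigroup of $\mathcal A$ killed at collisions. Hence $u=\cF\cZ/\Pi$ satisfies
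\begin{equation}\label{eq:dyson}
u(t)=e^{-\alpha_ms}e^{s\mathcal L}u(t-s),\qquad\|u(t-s)\|_{L^2(\Pi^4)}=O(e^{\gamma s})\quad\text{as }s\to\infty.
\end{equation}

Under $\mathcal L$, the mean angle is a Brownian motion of variance $\kappa s/m^2$, independent of the differences between angles. By $\rho^2$-invariance, $u$ is $\pi$-periodic in the mean angle. Its non-constant Fourier modes therefore decay at rate at least $2\kappa/m^2$. Now
\[
\alpha_2+\kappa/2=2+\iota>\gamma,\qquad\alpha_4+\kappa/8=1+6/\kappa>\gamma,
\]
so these modes vanish by \eqref{eq:dyson}. With Step 2, this proves that $F=0$ for $n=1$, and we may take $m=4$.

On vectors $v$ with $\sum v_i=0$, the derivative of the drift of $\mathcal L$ has quadratic form
\[
-\frac1m\sum_{i<j}\frac{(v_i-v_j)^2}{\sin^2\theta_{ij}}\le-|v|^2.
\]
By the Bakry--\'Emery criterion, the process of differences has spectral gap at least $1>\kappa/8$. So \eqref{eq:dyson} forces $u=ce^{-\alpha_4t}$, with one constant $c$ for each of the two external patterns. The map $\rho$ exchanges these two cases, so the constants have the same sign. Replacing $F$ by $-F$ if needed, $F$ is either zero on all polygons with $n=2$, or positive on all of them.

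\paragraph{Step 4: Conclusion.}
Apply \eqref{eq:field} with a rectilinear annulus of fixed outer radius and inner radius $r\to0$. By (F3), flowers with $n\ge3$ contribute $O(r^{2+c_6-\gamma})=o(1)$. Hence $F\ge0$ on all polygons.

Now let $D$ be a disc with $n=0$. Then $0=\EE_D[F(\cD_A)]$, and $\cD_A$ has four marked points with positive probability, by (F1) and Proposition \ref{prop:poly}(ii). So $F=0$ for $n=2$. The same limit $r\to0$ then gives $F=0$ everywhere.
\end{proof}

\subsection{Completing the proof of Proposition \ref{prop:gap}}

We may assume that $f$ is real. Let $[f]_s=\max_\xi|\phi^\xi_{\Lambda_s}[f]|$, which is non-increasing in $s\ge r$. By (F2), $[f]_s\lesssim\Delta(r,s)\phi[|f|]$ for $s\ge2r$.

\paragraph{Step 1: The case $g=1$.}
We claim that there is $J$ such that, for all $\rho$-invariant $f$ as in the statement and all $R\ge2^Jr$,
\begin{equation}\label{eq:improve}
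[f]_{2R}\le2^{-\gamma}\max_{0\le j\le J}2^{-\gamma j}[f]_{2^{-j}R}.
\end{equation}
Suppose not. Take counterexamples with $J\to\infty$, normalised so that the maximum equals $1$, and rescale the lattice to mesh $h=1/R$. On lattice polygons, set $F_h(D)=\phi_D[f]$. For each fixed $s\le1$, eventually $|F_h(D)|\lesssim s^{-\gamma}$ whenever $D\supset\overline B_s$. Also $F_h(D)=\phi_D[F_h(\cD_A)]$ by the Markov property.

The total variation statement in Proposition \ref{prop:poly}(ii) makes the $F_h$ asymptotically equicontinuous at each tame polygon. By separability, there are a subsequence and a function $F$ such that $F_h(D^h)\to F(D)$ whenever $D$ is tame and $D^h\to D$. The weak convergence in Proposition \ref{prop:poly}(ii) gives \eqref{eq:field}. So $F$ extends to a $\rho$-invariant field, which is constant by Proposition \ref{prop:liouville}. The constant is zero because $\phi[F_h(\cD_A)]=\phi[f]=0$.

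Take a small rectilinear annulus $A$. By (F2), $[f]_{2R}\lesssim\phi[\max|F_h(\cD_A)|]$, where the maximum is over external patterns. This tends to $0$, contradicting $[f]_{2R}>2^{-\gamma}$. This proves \eqref{eq:improve}, and iteration gives
\[
[f]_s\lesssim(r/s)^\gamma[f]_{2r}\lesssim(r/s)^\gamma\phi[|f|]\qquad(s\ge2r).
\]

\paragraph{Step 2: General $g$.}
Reveal the annuli $\Lambda_R\setminus\Lambda_s$ for $s=R/2,R/4,\dots$, and stop when at most four strands cross, or when $s<4r$. By (F2) and (F3), the probability of stopping at $s$ is $\lesssim(s/R)^{2+c_6}$.

Suppose four strands cross. Then $g$ depends on the inside of $\Lambda_s$ only through which of the two pairings of these strands it realises. The two ways of pairing them outside give two boundary conditions on $\Lambda_s$. These weight the inner pairings by $(q,\sqrt q)$ and $(\sqrt q,q)$, so their partition functions differ by a factor at most $\sqrt q$. As $q\ne1$, the two vectors form a basis. The conditional expectation of $fg$ is therefore a bounded linear combination of the expectations of $f$ under these boundary conditions, and it is $\lesssim[f]_s$.

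If fewer strands cross, $g$ is determined and the same bound holds. If more cross, then $s<4r$, and the conditional expectation is $\lesssim\phi[|f|]$ by (F2). Summing over $s$ proves both estimates, since $\iota$ and $\gamma$ are smaller than $2+c_6$.\qed

\section{Erasing the random environment}\label{sec:erase}

\subsection{Statement of the result and setup of the proof}

Set $\Gamma(r,R)=\Delta(r,R)^2$ if $q>2$, and $\Gamma(r,R)=(r/R)^\gamma$ if $q\le2$. By (F5) and the choice of $\gamma$, in all cases $\Delta(r,R)^2+(r/R)^\gamma\lesssim\Gamma(r,R)$.

A \emph{weight} on a box $Q$ is a complex function $w$ of its internal pattern $\alpha$. Put
\[
Z_x(w)=\sum_\omega w(\alpha(\omega))\,\sqrt q^{\,\#\{\text{loops inside }Q\}}\prod_{e\in Q}(1+x_es_e).
\]
A boundary condition corresponds to the weight giving a factor $\sqrt q$ to each loop that it forms with $\alpha$. Let $\lambda$ denote any non-zero combination of such weights with non-negative coefficients. The associated probability measure $\phi^\lambda_x$ is a mixture of FK measures. A weight is \emph{admissible} if it is a non-zero multiple of some $\lambda(1+g)$ with $\sup|g|<1/8$. In that case $Z_x(w)\ne0$, and we choose $\log Z_x(w)$ continuously in $x$.

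For $Q\subset Q'$, summing over the tiles of $Q'\setminus Q$ turns a weight $w$ on $Q'$ into a weight $T_xw$ on $Q$. This preserves admissibility, because
\[
T_x(\lambda(1+g))=(T_x\lambda)\big(1+\phi_x^\lambda[g|\alpha]\big).
\]
A \emph{functional} on $Q$ is a bounded map $\Psi$ from admissible weights to a complex Banach space. It is required to be invariant under scalar multiples, and $g\mapsto\Psi(\lambda(1+g))$ must be holomorphic for each $\lambda$. Let $\|\Psi\|$ be the diameter of its range. By Cauchy's estimates, the first two derivatives in $g$ are $\lesssim\|\Psi\|$ on $\{\sup|g|\le1/10\}$. The composition $\Psi\circ T_x$ is a functional on $Q'$, and $\|\Psi\circ T_x\|\le\|\Psi\|$. When $x$ is random, we regard it as $L^p$-valued.

\begin{lemma}\label{lem:pure}
Let $Q\subset\Lambda_r\subset\Lambda_R\subset Q'$ and let $\Psi$ be a functional on $Q$. Then $\|\Psi\circ T_0\|\lesssim\Delta(r,R)\|\Psi\|$. If $Q$ and $\Psi$ are $\rho$-invariant, then $\|\Psi\circ T_0\|\lesssim\Gamma(r,R)\|\Psi\|$.
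\end{lemma}
\begin{proof}
We may assume that $R/r$ is large and that $Q'=\Lambda_R$. Let $\lambda_0$ be the weight on $Q$ induced by $\phi$, which is $\rho$-invariant if $Q$ is. For $w=\lambda(1+g)$, write $T_0w$ as a multiple of $\lambda_0(1+u)$ with $\phi[u]=0$. For any $f=f(\alpha)$ with $\phi[f]=0$, one has
\[
\phi[fu]=\phi^\lambda[f(1+g)]/\phi^\lambda[1+g].
\]
Proposition \ref{prop:gap} and $L^1$--$L^\infty$ duality give $\sup|u|\lesssim\Delta(r,R)$, which proves the first bound.

In the invariant case they also give $\sup|\bar u|\lesssim(r/R)^\gamma$, where $\bar u$ is the average of $u$ under $\rho$. The derivative of $\Psi$ at $\lambda_0$ takes the same value on $u$ and on $\bar u$. By Taylor's formula, $\Psi(T_0w)$ is within $C(\sup|\bar u|+\sup|u|^2)\|\Psi\|$ of $\Psi(\lambda_0)$.
\end{proof}

Fix $p\ge2$ and a symmetric law $\mu$ on $(-1,1)$ with $L^p$ norm at most $\sigma\le1$. Let $\mu_t=t\mu+(1-t)\delta_0$. Fix also $a\ge0$, which is zero except in Section \ref{sec:opt}. A law is \emph{allowed} if its $L^p$ norm is at most $\sigma$ and it can be coupled to some $\mu_t$, $t\in[0,1]$, within $L^1$ distance $a$. The allowed laws form a convex set.

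A \emph{grid} is a nested sequence of partitions of the tiles into squares of side $3^j$, called $j$-blocks. For a block $B$, let $kB$ be the concentric box $k$ times larger. Write $Q_j=Q_j(e)=3B$, where $B$ is the $j$-block containing $e$. A \emph{$j$-environment} has independent coordinates, with an allowed law that is constant on each $j$-block. To \emph{erase} a set of tiles is to put $x=0$ on it. For $\ell=3^j$, define
\[
\eps_j=\sigma\min(\sqrt p,\ell)\,\ell\Delta(\ell)+\sigma^2S(\ell)+a\ell^2\Delta(\ell),\qquad
S(\ell)=\begin{cases}\ell^{1-\gamma/2}&q<2,\\ \ell^{2-\gamma}&q=2,\\ \ell^2\Delta(\ell)^2&q>2.\end{cases}
\]
Note that $\eps_{j+1}\asymp\eps_j$.

\begin{proposition}\label{prop:erase}
There are $c_0,C_1,C_2>0$, independent of $p,\mu,\sigma,a$, such that the following statements hold for every grid whenever $\sum_{i\le j}\eps_i\le c_0$.
\begin{itemize}
\item[$(E_j)$] Let $x$ be a $j$-environment, and let $x'$ be obtained by erasing a $j$-block $B$. For admissible weights $w_1,w_2$ on $3B$, set $Y(x)=\log Z_x(w_1)-\log Z_x(w_2)$. Then $\|Y(x)-Y(x')\|_p\le C_1\eps_j$.
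\item[$(P_j)$] Let $x$ be a $j$-environment and $\Psi$ a functional on $Q_i(e)$, with $i\le j$. On $Q_j(e)$,
\[
\|\Psi\circ T_x\|\le C_2\,\Delta(3^i,3^j)\|\Psi\|.
\]
If moreover $Q_j(e)$ is centred at $e$, all its tiles have the same law $\mu_t$, and $\Psi$ is invariant under the quarter turn about $e$, then
\[
\|\bE[\Psi\circ T_x]\|\le C_2\,\Gamma(3^i,3^j)\|\Psi\|.
\]
\end{itemize}
\end{proposition}

Let $g$ be a function with $|g|\le1$ that depends on the edges of $3B$ only through their internal pattern. It may depend arbitrarily on the other edges. Condition on the environment outside $3B$, and apply $(E_j)$ to the weights induced by $1+g/9$ and by $1$. This gives
\begin{equation}\label{eq:obs}
\|\phi_x[g]-\phi_{x'}[g]\|_p\lesssim C_1\eps_j.
\end{equation}
Here $\phi_x$ is the measure on any domain containing $3B$ with a planar boundary condition, possibly conditioned on the states of some edges outside $3B$. One may take for $g$ the indicator of a crossing of an annulus containing $3B$.

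\subsection{A preliminary estimate}

Statement $(E_j)$ concerns fixed weights. To compare functionals, we need a bound valid for all inner patterns at once.

Fix a large integer $b$. For $k\ge3b+2$, put $\bar k=k-3b-1$. Let $A_1,A_2,A_3$ be the annuli between consecutive boxes of
\[
Q_{\bar k}\subset Q_{\bar k+b}\subset Q_{\bar k+2b}\subset Q_{k-1}.
\]
Let $\cG_k$ be the event, for the environment, that primal and dual crossings of each $A_i$ have probability at most $1/10$ under every boundary condition on $A_i$. If $(E_{\bar k-1})$ holds, then for every $k$-environment
\begin{equation}\label{eq:good}
\bP[\cG_k^c]^{1/p}\lesssim C_1\eps_k.
\end{equation}
Indeed, up to a factor $q$, a primal crossing is most likely when the hole is open and the outer boundary is wired. Erase the boundedly many $(\bar k-1)$-blocks $B$ with $3B\subset A_i$. By (F1), the crossing probability is then at most $1/100$ if $b$ is large. Now use \eqref{eq:obs} and Markov's inequality. Dual crossings are treated in the same way.

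\begin{lemma}\label{lem:smooth}
Let $x,x'$ be random environments that agree on $Q_{k-1}$, and let $w$ be admissible on $Q_{k+2}$. For an internal pattern $\beta$ of $Q_{\bar k+2b}$, set $X(\beta)=\log T_xw(\beta)-\log T_{x'}w(\beta)$. Let $p'\ge1$. Suppose that $\|X(\beta)-X(\beta')\|_{p'}\le\eta$ for all $\beta,\beta'$, conditionally on the environment in $Q_{k-1}$. Then every functional $\Psi$ on $Q_{\bar k}$ satisfies
\[
\|\Psi(T_xw)-\Psi(T_{x'}w)\|_{p'}\lesssim\big(\eta+\bP[\cG_k^c]^{1/p'}\big)\|\Psi\|.
\]
\end{lemma}
\begin{proof}
We work on $\cG_k$, where \eqref{eq:ratio} holds across each $A_i$. Write $w=\lambda(1+g)$, and let $\alpha$ be the internal pattern of $Q_{\bar k}$.

With probability at least $0.9$, no strand crosses $A_2$. The pattern of $Q_{k+2}$ is then determined by the edges outside $Q_{\bar k+b}$. By \eqref{eq:ratio} across $A_1$, the conditional laws of this pattern given the various $\alpha$ have a common part of mass $0.7$. Hence $T_{x'}w$, as a weight on $Q_{\bar k}$, is a multiple of $\lambda'(1+g')$ with $\sup|g'|\le1/16$.

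Next, use \eqref{eq:ratio} across $A_1$ and $A_3$. Given $\alpha$, under both $\phi_x^\lambda$ and $\phi_{x'}^\lambda$, the law of the configuration in $A_2$ is at most twice its law under $\phi^0_{Q_{k-1},x}$. If $2n$ strands cross $A_2$, this configuration leaves at most $4^n$ possibilities for $\beta$. Exploring the crossing clusters one at a time shows that $n\ge m$ has probability at most $10^{-m}$. So all the conditional laws of $\beta$ given $\alpha$ are dominated by one measure $\nu$ of mass at most $4$, which depends only on the environment in $Q_{k-1}$. Fix $\beta_0$ and set
\[
I=\sum_\beta\nu(\beta)\min\{|X(\beta)-X(\beta_0)|,1\}.
\]
Minkowski's inequality gives $\|I\mathbf 1_{\cG_k}\|_{p'}\le4\eta$.

Write $T_xw(\alpha)=\sum_\beta K(\alpha,\beta)T_xw(\beta)$, where the kernel $K\ge0$ is the same for $x$ and $x'$. Dividing the summands by $T_xw(\alpha)$ gives a complex measure $\pi_x$ on patterns $\beta$, of total mass $1$ and with $|\pi_x|\le\frac97\nu$. The same holds for $x'$, and
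\[
\pi_x=c_\alpha e^{X-X(\beta_0)}\pi_{x'},\qquad c_\alpha=e^{X(\beta_0)}\frac{T_{x'}w(\alpha)}{T_xw(\alpha)}.
\]
Summing over $\{|X-X(\beta_0)|\le1\}$ yields $1+O(I)=c_\alpha(1+O(I))$, uniformly in $\alpha$. If $I$ is small, $T_xw$ is therefore a multiple of $\lambda'(1+g'+O(I))$, and the two values of $\Psi$ differ by $O(I)\|\Psi\|$. If $I$ is not small, or if $\cG_k$ fails, we use the bound $\|\Psi\|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:erase}}

\paragraph{Step 0: The effect of one edge.}
Let $x^e$ be $x$ with $e$ erased. Then
\begin{equation}\label{eq:edge}
Z_x(w)=Z_{x^e}(w)\,(1+x_em_e(w)),\qquad m_e(\lambda(1+g))=\frac{\phi^\lambda_{x^e}[s_e(1+g)]}{\phi^\lambda_{x^e}[1+g]}.
\end{equation}
Given the other edges, the mean of $s_e$ under $\phi^\lambda_{x^e}$ is at most $\frac{\sqrt q-1}{\sqrt q+1}\le\frac13$ in modulus. So $|m_e|\le11/21$, and $|\log(1+x_em_e)|\lesssim|x_e|$. This proves $(E_0)$ and $(E_1)$.

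\paragraph{Step 1: The statements $(E_k)$, $k<j$, imply $(P_j)$.}
We treat both bounds together. For the first, let $\Psi_k=\Psi\circ T_x$ on $Q_k$, and $d_k=\Delta(3^k)$. For the second, let $d_k=\Gamma(1,3^k)$ and take expectations of all the functionals below. They are then $\rho$-invariant, because $\mu_t$ is symmetric.

Let $k_0=i+3b+2$. We may assume $j>k_0$. For $k_0\le k\le j-1$, let $x^{(k)}$ be $x$ with $Q_{j-1}\setminus Q_k$ erased, so that $x^{(j-1)}=x$. By Lemma \ref{lem:pure}, the functional associated with $x^{(k_0)}$ has diameter $\lesssim(d_j/d_i)\|\Psi\|$.

The environments $x^{(k+1)}$ and $x^{(k)}$ differ by erasing boundedly many $(k-1)$-blocks $B$, all with $3B\subset Q_{k+2}\setminus Q_{k-1}$. For fixed $\beta$, the quantity $T_xw(\beta)$ is the partition function of an admissible weight on $3B$. So $(E_{k-1})$ gives the hypothesis of Lemma \ref{lem:smooth} with $p'=p$ and $\eta\lesssim C_1\eps_k$. Together with \eqref{eq:good}, this bounds the difference of the two functionals on $Q_{k+2}$ by $CC_1\eps_k\|\Psi_{\bar k}\|$.

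Both environments vanish on $Q_{j-1}\setminus Q_{k+2}$. By Lemma \ref{lem:pure}, the diameter of this difference gains a factor $Cd_j/d_k$ on $Q_j$. Summing over $k$ gives
\[
\frac{\|\Psi_j\|}{d_j}\le C\frac{\|\Psi\|}{d_i}+CC_1\sum_{k=k_0}^{j-2}\eps_k\frac{\|\Psi_{\bar k}\|}{d_{\bar k}}.
\]
If $CC_1c_0\le1/2$, induction gives $(P_j)$ with $C_2=2C$. This constant does not depend on $C_1$.

\paragraph{Step 2: Fluctuations of $Y$.}
Assume $(P_k)$ for $k<j$, with $j\ge2$, and let $\ell=3^j$. Let $B^+$ be the union of the boxes $Q_{j-1}(e)$ for $e\in B$. For $e\in B^+$, one has $Q_{j-1}(e)\subset3B$. We condition on the environment outside $B^+$, and write $\bE^+$ for the conditional expectation.

The map $w\mapsto m_e(w)$ is a bounded $L^p$-valued functional on $Q_0(e)$. By $(P_{j-1})$,
\begin{equation}\label{eq:infl}
\|m_e(w_1)-m_e(w_2)\|_p\lesssim\Delta(\ell).
\end{equation}
Reveal the $x_e$, $e\in B^+$, one at a time. As $m_e$ is independent of $x_e$, \eqref{eq:edge} and \eqref{eq:infl} bound each martingale increment of $Y(x)$ by $C\sigma\Delta(\ell)$ in $L^p$. We sum these with the triangle inequality, or with the martingale inequality $\|\sum D_e\|_p^2\lesssim p\sum\|D_e\|_p^2$ of \cite{Rio}. This gives
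\begin{equation}\label{eq:fluct}
\|Y(x)-\bE^+Y(x)\|_p\lesssim\sigma\min(\sqrt p,\ell)\,\ell\Delta(\ell).
\end{equation}
The same holds for $x'$.

\paragraph{Step 3: Drift of $Y$.}
Suppose the law on $B$ moves linearly from one allowed law $\nu'$ to another $\nu$. By \eqref{eq:edge}, the derivative of $\bE^+Y$ is
\begin{equation}\label{eq:drift}
\sum_{e\in B}\bE^+\big[V(m_e(w_1))-V(m_e(w_2))\big],\qquad V(m)=\int\log(1+xm)\,(\nu-\nu')(dx).
\end{equation}
First interpolate between the law on $B$ and the nearby $\mu_t$. Then $|V|\lesssim a$, so $(P_{j-1})$ bounds \eqref{eq:drift} by $Ca\ell^2\Delta(\ell)$.

Next, decrease $t$ to $0$. The function in \eqref{eq:drift} is now
\[
U(m)=\int\log(1+xm)\,\mu(dx)=\frac12\int\log(1-x^2m^2)\,\mu(dx).
\]
It is even, and $|U|\lesssim\sigma^2$. The quarter turn about $e$ changes the sign of $m_e$, and it maps an environment of law $\mu_t$ to one of the same law. Hence $w\mapsto\bE[U(m_e(w))]$ is $\rho$-invariant on every box centred at $e$ and contained in $B$.

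Let $d$ be the distance from $e$ to the complement of $B$. Use the second bound of $(P_k)$ in a grid centred at $e$, up to a scale $3^k\asymp d$ with $k\le j-2$; skip this if $d=1$. Then use the first bound of $(P_{j-1})$ in the original grid. The term of $e$ in \eqref{eq:drift} is thus $\lesssim\sigma^2\Gamma(1,d)\Delta(d,\ell)$. Since $\Delta^2\lesssim\Gamma$, the sum is
\begin{equation}\label{eq:driftsum}
\lesssim\sigma^2\ell\sum_{d\le\ell}\Gamma(1,d)\Delta(d,\ell)\lesssim\sigma^2\ell\,\Gamma(1,\ell)^{1/2}\sum_{d\le\ell}\Gamma(1,d)^{1/2}\lesssim\sigma^2S(\ell).
\end{equation}
With \eqref{eq:fluct}, this proves $(E_j)$ with $C_1$ depending only on $C_2$. Choosing $C_2$, then $C_1$, then $c_0$ closes the induction.\qed

\section{The random bond critical window}\label{sec:main}

\subsection{Crossing probabilities inside the window}\label{sec:inside}

\begin{proof}[Proof of Theorem \ref{thm:moments} and of the first item of Theorem \ref{thm:window}]
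Take $a=0$, and suppose that $\sum_{3^j\le N}\eps_j\le c_0$. For a $j$-block $B$, consider the annulus $A=21B\setminus11B$. Erase the $j$-blocks $B'$ with $3B'\subset A$. By (F1), $A$ then contains a primal circuit with probability at least some $2\delta_0(q)>0$ under free boundary conditions. The dual statement holds too. By \eqref{eq:obs}, both probabilities are at least $\delta_0$ in the original environment, except with $\bP$-probability $(C\eps_j)^p$.

A crossing of a large rectangle $\cR$ is implied by circuits in boundedly many such annuli contained in $\cR'$. The FKG inequality then bounds its probability from below. For rectangles of bounded size, it suffices that all $|x_e|\le1/2$. A union bound gives, for some $\delta(q)>0$,
\begin{equation}\label{eq:union}
1-\bP[\RSW(\delta,N)]\lesssim\sum_{3^j\le N}(N/3^j)^2(C\eps_j)^p.
\end{equation}

For Theorem \ref{thm:moments}, take $\sigma=\|x_e\|_p$, and $\gamma>2-\eta$ if $q=2$. We may assume that $\vartheta=\sqrt p\,\sigma M(N)$ is small. By (F5), $\eps_j\lesssim\vartheta\,(3^j/N)^c$ for some $c>0$. So \eqref{eq:union} applies, and its right side is at most $(C\vartheta)^p$ once $cp\ge3$.

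For $q>2$, the first item of Theorem \ref{thm:window} follows. For $q<2$, take $\sigma=\sigma_N$ and $p=3\log N$. Since $1<\iota<2$ and $\gamma>2$,
\[
\sum_j\eps_j\lesssim\sigma p\,\Delta(\sqrt p)+\sigma^2\lesssim\sigma_N/\W_*(N)\to0.
\]
The right side of \eqref{eq:union} is then eventually $\lesssim N^2e^{-p}=1/N$.
\end{proof}

\subsection{Disorder of fixed strength}

\begin{proof}[Proof of Theorem \ref{thm:irrelevant}]
Take $p=2$ and $a=0$. Then $\eps_j\lesssim\sigma_03^{-cj}$, so Proposition \ref{prop:erase} applies at all scales if $\sigma_0$ is small. By Borel--Cantelli, almost surely the circuit bounds of Section \ref{sec:inside} hold around the origin at all large scales. So there is no infinite primal or dual cluster, and the infinite-volume measure is unique.

Let $G$ be a bounded Lipschitz function of the loops rescaled by $1/N$, and fix $\eta>0$. Cover $\Lambda_{N/\eta^2}$ by $j$-blocks with $3^j\asymp\eta N$. Split them into nine classes, in each of which the boxes $3B$ are disjoint.

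Fix a class. In each of its boxes $3B$, replace the configuration by a fixed representative of its internal pattern. This only creates or removes loops inside these boxes, and moves the other rescaled loops by $O(\eta)$. Thus $G$ is within $O(\eta)$ of a function to which \eqref{eq:obs} applies for every block of the class. Erasing the nine classes in turn gives an environment $x'$ which vanishes on $\Lambda_{N/\eta^2}$, and
\[
|\phi_x[G]-\phi_{x'}[G]|\le O(\eta)+Y_N,\qquad\|Y_N\|_2\le C(\eta,G)N^{-c}.
\]
Similarly, $G$ is within $O(\eta)$ of a function of the configuration in $\Lambda_{N/\eta}$ and its external pattern. By Lemma \ref{lem:TV} and (F5), $|\phi_{x'}[G]-\phi[G]|=O(\eta)$.

By Borel--Cantelli, $Y_N\to0$ almost surely along $N_k=e^{\sqrt k}$. Since $N_{k+1}/N_k\to1$, the intermediate dilations change $G$ by $o(1)$. As $\eta$ is arbitrary, $\phi_x[G]-\phi[G]\to0$ almost surely. Apply this to a countable convergence-determining family of functions $G$, and conclude with (F6).
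\end{proof}

\subsection{Optimality of the window}\label{sec:opt}

\begin{proof}[Proof of the second item of Theorem \ref{thm:window}]
We use rare regions \cite{Gri} when $q<2$, and a change of measure in the spirit of \cite{CCFS} when $q>2$.

\paragraph{Step 0: Rare regions.}
Choose $v>0$ with $\bP[\chi_e\ge v]>0$. If $c$ is small, then with probability tending to $1$ some box of side $c\sqrt{\log N}$ has $\chi_e\ge v$ throughout. If $\sigma_N/\W(\sqrt{\log N})\to\infty$, then (F4) and monotonicity show that $\RSW(\delta,N)$ fails in this box. This settles the case $q<2$. For $q>2$, it lets us assume that $\sigma=\sigma_N\to0$.

\paragraph{Step 1: Tilting the environment.}
Fix $p=p(q)$ large, then $K$ large, then $\vartheta$ small. Choose $L$ with $\sigma L\Delta(L)\asymp\vartheta$, so that $L\to\infty$ and $N/L\to\infty$. Let $\mu$ be the law of $x_e$, and set
\[
a=K\W(L),\qquad\tau=\frac a{\bE|x_e|}=O\Big(\frac K{\vartheta L}\Big),\qquad\tilde\mu(dx)=(1+\tau\,\mathrm{sgn}\,x)\,\mu(dx).
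\]
The law $\tilde\mu$ has mean $a$. It is obtained from $\mu$ by flipping negative values with probability $\tau$. So $\nu_t=t\tilde\mu+(1-t)\delta_a$ can be coupled to $\mu_t$ within $L^1$ distance $a$, and it is allowed.

Let $\ell=3^j$ be maximal such that $a\ell^2\Delta(\ell)$ is below a small constant. Then Proposition \ref{prop:erase} applies up to level $j$. The ratio $L/\ell$ is large, and bounded in terms of $K$.

We claim that $(E_j)$ holds with bound $O(\vartheta)$ when a block of law $\tilde\mu$ is replaced by the constant $a$, instead of being erased. The fluctuations \eqref{eq:fluct} are $O(\vartheta)$. Along the interpolation $\nu_t$, the function in \eqref{eq:drift} is $U+O(a\sigma)$, because $\tilde\mu$ and $\delta_a$ have the same mean. The error contributes $O(\sigma a\ell^2\Delta(\ell))=o(1)$. By \eqref{eq:driftsum}, the claim will follow once we know that, on boxes $Q_i$ centred at $e$ with $i\le j$, and under the law $\nu_t$,
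\begin{equation}\label{eq:tilt}
\|\bE[U(m_e)]\|\lesssim\sigma^2\Delta(3^i)^2.
\end{equation}

\paragraph{Step 2: Proof of \eqref{eq:tilt}.}
This bound holds under $\mu_t$ by $(P_i)$. Let $y^{(k)}$ have law $\mu_t$ in $Q_k$ and $\nu_t$ outside. Then the bound holds for $y^{(i-1)}$. For $k=3b+2$, the functionals on $Q_k$ under $y^{(k)}$ and under $\nu_t$ differ by $O(a\sigma^2)$.

To compare $y^{(k)}$ and $y^{(k+1)}$, switch the tiles of $Q_{k+1}\setminus Q_k$ from one coupled value to the other at independent uniform times. At each time, the law on this annulus is allowed. By \eqref{eq:edge} and \eqref{eq:infl}, the hypothesis of Lemma \ref{lem:smooth} holds with $p'=1$ and $\eta\lesssim a9^k\Delta(3^k)$. The event $\cG_k$ involves only the symmetric part of the environment. So \eqref{eq:good}, with $a=0$, gives $\bP[\cG_k^c]\lesssim(\sigma3^k\Delta(3^k))^p$.

Apply Lemma \ref{lem:smooth} to the functional $\bE[U(m_e)]$ on $Q_{\bar k}$, whose diameter is $\lesssim\sigma^2\Delta(3^k)^2$. Then propagate each difference to $Q_i$ with the first bound of $(P_i)$. The total is
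\[
\lesssim\sigma^2\Delta(3^i)^2\sum_{k\le i}\frac{a9^k\Delta(3^k)+(\sigma3^k\Delta(3^k))^p}{\Delta(3^k,3^i)}.
\]
Since $\iota<1$ and $p$ is large, (F5) bounds the summands by $C3^{-c(i-k)}$. This proves \eqref{eq:tilt}.

\paragraph{Step 3: Conclusion.}
Let $\cR$ be a $2$ by $1$ rectangle of size $L$. A dual crossing of $\cR$ crosses one of boundedly many annuli of size $\asymp L$ contained in $\cR'$. For each such annulus $A$, replace $\tilde\mu$ by the constant $a$ on all $j$-blocks with $3B\subset A$. By the claim and the derivation of \eqref{eq:obs}, the dual crossing probability of $A$ changes by at most $C(K)\vartheta$ in $L^p$. After the replacement, it tends to $0$ as $K\to\infty$ by (F4).

So for suitable $K$ and $\vartheta$, the rectangle $\cR$ violates $\RSW(\delta,N)$ with probability at least $1/2$ under $\tilde\mu$. By Cauchy--Schwarz, it does so under $\mu$ with probability at least $\frac14(1+\tau^2)^{-CL^2}$. This is bounded below as $N\to\infty$. The torus contains order $(N/L)^2$ disjoint translates of $\cR'$, and their environments are independent. Hence $\bP[\RSW(\delta,N)]\to0$.
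\end{proof}

\appendix
\section{Convergence in polygons}\label{app}

We prove Proposition \ref{prop:poly} by comparing a given polygon with random flowers of the plane measure. A comparison of this kind, for boundary conditions of one colour, is used in \cite{Pei}.

\paragraph{Step 0: Flowers in the plane.}
Couple the lattice loops to their limit in (F6). Cover $\partial A$ by $O(1/\eps)$ boxes of size $\eps$, and use the half-plane bound in (F3). Almost surely, no point of $\partial A$ has three macroscopic alternating arms on one side of $\partial A$. In particular, no limiting strand touches $\partial A$ without crossing it, and the tips are distinct.

It follows that the long explored strands converge uniformly, and so does their external pattern. The other explored strands are small and attached to $V^c$. The explored sets are therefore uniformly locally connected, and the flowers converge by \cite[Corollary 2.4]{Pom}. The circuit events converge as well. Indeed, $A$ contains a primal circuit if and only if it contains a loop around $H$, or $\cD_A$ is entirely wired. The same argument applies to any convergent sequence of ensembles whose limit has the above properties.

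We check that the limit flower is tame. Suppose two points of the closed wired arcs in $\partial\DD$ have the same image $z$. The images of the two radii form a Jordan curve which meets the explored set only at $z$ and encloses part of it. Some explored strand reaches that part through $z$. So $z\notin\partial H$, since strands stop there.

If $z$ lies in the interior of $A$, this strand provides a dual arm on each side of the curve. On the lattice, each radius is also flanked by two pieces of wired arc. This gives six disjoint arms of types $110110$ from any small box around $z$, which is excluded by (F3) and a union bound. If $z\in\partial V$, the enclosed side carries three alternating arms in a half-plane, which was excluded above. Free arcs are treated by duality.

\paragraph{Step 1: Prescribing a flower.}
Let $J$ be a rectilinear Jordan curve around $0$, with $2n$ marked points, colours and an external pattern. Let $A'$ be a thin rectilinear neighbourhood of $J$. Let $\cU$ be the event that $\cD_{A'}$ has the same number of tips, colours and pattern, and that each of its arcs is close to the corresponding arc of $J$. We choose the tolerance so that $\cU$ is a continuity event.

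The probability $\phi[\cU]$ stays bounded below as $h\to0$, by the usual construction with (F1). First require dual paths in $A'$ along the free arcs, attached to dual crossings of $A'$ near the marked points, and joined outside as prescribed. Reveal them from the side away from the wired arcs. Then require primal paths along the wired arcs which touch these dual crossings, with their own crossings of $A'$ and connections outside. This has conditional probability bounded below, because (F1) holds in arbitrary quads. The paths form a circuit which exactly $2n$ strands cross.

By Step 0 and (F7), the configuration inside the flower under $\phi[\,\cdot\,|\cU]$ converges to a mixture of laws $\PP_{D'}$. Now let the marked domain bounded by $J$ tend to $D$ in the Carath\'eodory sense, with vanishing tolerance. By (F7), this mixture tends to $\PP_D$ in conformal coordinates. By Lemma \ref{lem:order} and (F1), the measures $\phi[\,\cdot\,|\cU]$ have bounded density with respect to $\phi$ near $A$. This bound passes to the limit, so the almost sure properties of Step 0 hold under $\PP_D$. This proves (i).

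\paragraph{Step 2: Bracketing a tame polygon.}
Let $D$ be tame. Remove from $\DD$ a thin neighbourhood of each closed wired arc. The image of the rest under $\psi_D$ is a Jordan domain $\Omega$, because $\psi_D$ is injective on the free arcs. Choose $J$ so that its wired arcs cut across $\Omega$ next to the removed neighbourhoods, and its free arcs run just outside $\overline\Omega$. Call the corresponding event $\cU^+$. Exchanging the colours in this construction defines $\cU^-$. Both curves can be taken arbitrarily close to $D$ in the sense of Step 1.

Let $D^\pm$ be lattice flowers sampled under $\phi[\,\cdot\,|\cU^\pm]$. For small $h$, the component of $0$ in $D^h\cap D^+$ is bounded only by free arcs of $D^h$ and wired arcs of $D^+$. We can therefore pass from $\phi_{D^h}$ to $\phi_{D^+}$ in three increasing steps. First condition the edges of $D^h$ outside this component to be open. Then wire together the pieces of each wired arc of $D^+$. The result is $\phi_{D^+}$ conditioned to be closed outside the component, and we remove that conditioning. In the same way, we pass from $\phi_{D^-}$ to $\phi_{D^h}$.

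Fix rectilinear domains $A\Subset K\Subset K'\Subset D$. By Lemma \ref{lem:order}, the probability of $O^+$ increases along this chain, and that of $O^-$ decreases. By Step 1, their means at both ends of the chain are arbitrarily close to their values under $\PP_D$. They are also bounded below by (F1). Lemma \ref{lem:order} then gives the following, for any $\eps>0$, suitable brackets and small $h$. With probability at least $1-\eps$ over $D^\pm$, all measures of the chain give each configuration in $K$ the same probability up to a factor $1+\eps$.

\paragraph{Step 3: The external pattern.}
Let $\zeta$ be the configuration in $K\setminus H$, and let $m$ be its number of crossing primal clusters. Let $\pi$ be the partition of these clusters given by the connections outside $H$, including boundary wirings. The pair $(\zeta,\pi)$ determines $\cD_A$ with its pattern. For every measure $P$ of the chain,
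\[
\frac{P[\zeta,\ H\text{ closed}]}{P[\zeta,\ H\text{ open}]}=c(\zeta)\,P\big[q^{|\pi|}\,\big|\,\zeta,\ H\text{ open}\big],
\]
where $c(\zeta)$ does not depend on $P$, and $|\pi|$ is the number of parts. So these conditional expectations agree up to $O(q^m\eps)$.

The conditional laws of $\pi$ are stochastically ordered along the chain. In a monotone coupling, distinct partitions have values of $q^{|\pi|}$ at least $q-1$ apart. These laws are therefore within $O(q^m\eps)$ in total variation. Changing the configuration in $H$ reweights $\pi$ by factors between $q^{-m}$ and $q^m$. Since $m$ is tight by (F1), the laws of $\cD_A$ under $\phi_{D^h}$ and $\phi[\,\cdot\,|\cU^+]$ are arbitrarily close in total variation. The event $\cU^+$ does not depend on the approximation $D^h$. With Step 1, this proves (ii).

Each tame polygon has lattice approximations, obtained from $\psi_D((1-\eps)\DD)$. Part (iii) follows from (ii) by a diagonal argument and the lower semicontinuity of total variation.

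\paragraph{Step 4: A short arc.}
By duality, assume that the short arc in (iv) is wired, and work on the lattice. By (F1), with probability $1-o(1)$, a dual crosscut within distance $\sqrt\eps$ times the radius separates this arc from $A$. Explore outwards from the arc to the first such crosscut, in a monotone coupling with the measure in which the arc is free. The crosscut is then dual in both configurations. Beyond it there remains at most one wired arc, so the two induced boundary conditions coincide, and the flowers can be coupled to agree. Letting $h\to0$ and using (ii) proves (iv).\qed

\end{document}
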